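\documentclass[a4paper]{amsart}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm,hcentering]{geometry}
\us{}epackage{amsmath,amsthm,amssymb}

\newtheorem*{maint}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ov}{\overline}

\title{On the nilpotent fundamental groups of plane curve complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

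\begin{abstract}
We show that every finitely generated nilpotent group embeds in a nilpotent group which is the fundamental group of the complement of a complex plane curve. The same holds with ``finite'' or ``virtually nilpotent'' in place of ``nilpotent''. In particular, nilpotent quasi-projective groups have unbounded derived length and satisfy no common law. For the main examples, we give an explicit quadratic presentation of the Malcev Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{plane curve group} is a group of the form $\pi_1(\PP^2\setminus C)$, where $C$ is a complex algebraic curve, possibly reducible. The problem of describing these groups goes back to Zariski \cite{Za}. Their Malcev Lie algebras are quadratically presented \cite{Mo}, \cite{Ko}, a condition which excludes most of the familiar nilpotent groups \cite{CT}. Until recently, nilpotent fundamental groups were expected to be virtually of class at most two, even for arbitrary smooth quasi-projective varieties. A first counterexample, metabelian and of class three, appeared in \cite{PR}. It leaves the question of how complicated a nilpotent fundamental group can be. We show that, at the level of subgroups, there is no restriction at all. Write $\UT_n(\ZZ)$ for the group of upper unitriangular integer matrices of size $n$.

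\begin{maint}\leavevmode
\begin{enumerate}
\item For every $r\geq 1$ there is a plane curve group $G_r$ which is nilpotent of class exactly $r$, and all of whose finite index subgroups contain a copy of $\UT_{r+1}(\ZZ)$.
\item Every finitely generated nilpotent group embeds in a nilpotent plane curve group.
\item Every finitely generated virtually nilpotent group embeds in a virtually nilpotent plane curve group, and every finite group embeds in a finite one.
\end{enumerate}
\end{maint}

Passing to finite covers, we get smooth affine surfaces whose fundamental groups are torsion-free nilpotent of class $r$ and of derived length $\lceil\log_2(r+1)\rceil$, the largest possible for this class. So nilpotent quasi-projective groups satisfy no common law, not even virtually. This contains a positive answer to the quasi-K\"ahler case of a question of Aguilar and Campana \cite[Question 25]{AC}, who asked whether the class can be arbitrarily large. Our method does not address the compact K\"ahler case.

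Two natural strengthenings of the theorem are false. Embeddings cannot be replaced by isomorphisms: the Heisenberg group $\UT_3(\ZZ)$ needs cubic relations, so it is not a plane curve group. Nor can one go beyond virtually nilpotent groups: a polycyclic quasi-projective group is virtually nilpotent by Arapura and Nori \cite{AN}, and Rogov \cite{Ro1} extended this to virtually solvable groups. Together with Rogov's result, the Main Theorem says that a finitely generated group embeds in a virtually solvable quasi-projective group if and only if it is virtually nilpotent.

The study of nilpotent fundamental groups in complex geometry was developed by Campana \cite{Ca} and by Carlson and Toledo \cite{CT}. In the quasi-projective setting, the class is known to be virtually at most two when the rank is at most seven \cite{Sh}, when a higher Albanese map of level at least three is dominant \cite{Ro2}, and for special varieties \cite{CDHP}, \cite{JL}. The example of Polevoy and Rogov \cite{PR} is birational to an abelian surface. They also report unpublished examples of Shimoji, of class three and higher, which they describe as close in spirit to theirs. We know of no earlier nilpotent quasi-projective group that is not virtually metabelian, and of no earlier nilpotent plane curve group that is not virtually of class at most two. For examples of finite non-abelian plane curve groups, see \cite{Za}, \cite{Deg} and \cite{Ul}.

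Section \ref{secweights} parallels the work of Cirici \cite{Ci} on compact complex surfaces. There, a small 1-model with restricted weights bounds the length of the relations of the Malcev Lie algebra, and leads to a presentation of it. We likewise give a presentation for the groups $G_r$. For hypersurface complements the model and its weights are those of Morgan and Kohno, and they leave room only for quadratic relations. The whole Malcev Lie algebra can then be read off from incidences in codimension two, and these can be prescribed.

The construction is as follows. Take $r+1$ distinct points in $\CC$. For each way of splitting them into two sets, choose a translation of one set relative to the other. Applying any selection of these translations gives a cube of configurations. Such cubes form a hyperplane arrangement complement $U$, and we show that $\pi_1(U)$ embeds in a product of pure braid groups. A change of variables enlarges $U$ to a hypersurface complement $X_r$ in which all loops of constant cubes are trivial. This forces $G_r=\pi_1(X_r)$ to be nilpotent, while an alternating sum over the vertices of the cube detects a commutator of length $r$.

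Several ingredients have precedents. Killing loops by adding exceptional divisors is the method of \cite{PR}, and birational changes of variables are used to produce central extensions in \cite{Deg} and \cite{Ul}. Deducing nilpotency from meridians with abelian normal closures is Milnor's argument for link groups \cite{Mi}. The cubes are reminiscent of the parallelepipeds of Host and Kra \cite{HK}.

\section{Cubes of configurations}\label{seccubes}

We use two standard facts. First, if $D$ is a divisor in a smooth connected variety $Y$, then $\pi_1(Y\setminus D)\to\pi_1(Y)$ is surjective. Its kernel is normally generated by one meridian for each irreducible component of $D$, and any two meridians of a component are conjugate. Second, the complement of a hypersurface in $\PP^N$, with $N\geq 2$, has the same fundamental group as its intersection with a general plane \cite{HL}.

By a \emph{hypersurface group} we mean a group $\pi_1(\CC^N\setminus\{f=0\})$, where $f$ is a non-zero polynomial. Hypersurface groups are closed under finite direct products. Adding the hyperplane at infinity, we see that they are plane curve groups.

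Fix $r\geq 1$. An \emph{edge} is a pair $e=\{i,j\}$ with $0\leq i<j\leq r$. For $z\in\CC^r$ we set $z_0=0$ and
\[
y_e(z)=z_j-z_i,\qquad \delta=\prod_e y_e,\qquad \Conf=\{z\in\CC^r;\ \delta(z)\neq 0\}.
\]
A \emph{cut} is a non-empty subset $K\subseteq\{1,\dots,r\}$. Denote by $\Kk$ the set of cuts and by $\one_K\in\CC^r$ the indicator vector of $K$. The set of cuts that \emph{cross} the edge $e$ is
\[
S(e)=\{K\in\Kk;\ y_e(\one_K)\neq 0\}=\{K\in\Kk;\ |K\cap e|=1\}.
\]
A cut crosses either none or exactly two of the edges of a triangle. For each $\sigma\subseteq\Kk$ consider the linear map
\[
p_\sigma:\CC^r\times\CC^{\Kk}\longrightarrow\CC^r,\qquad p_\sigma(z,t)=z+\sum_{K\in\sigma}t_K\one_K .
\]

\begin{defi}
Let $U=\bigcap_{\sigma\subseteq\Kk}p_\sigma^{-1}(\Conf)$ and $\Pi=\pi_1(U)$.
\end{defi}

Thus $U$ is the complement of the hyperplanes $H_{e,\sigma}$ defined by the linear forms
\[
y_{e,\sigma}=y_e\circ p_\sigma=y_e(z)+\sum_{K\in\sigma}y_e(\one_K)\,t_K .
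\]
The form $y_{e,\sigma}$ depends only on $e$ and $\sigma\cap S(e)$. The distinct hyperplanes are indexed by the pairs $(e,\alpha)$ with $\alpha\subseteq S(e)$. To $H=H_{e,\alpha}$ we attach the \emph{face}
\[
\Phi_H=\{\sigma\subseteq\Kk;\ \sigma\cap S(e)=\alpha\}.
\]
For a fixed edge $e$, these faces partition the set of subsets of $\Kk$.

\begin{lemm}\label{flats}
Three distinct hyperplanes of the arrangement meet in codimension two if and only if they are of the form $H_{e,\sigma},H_{f,\sigma},H_{g,\sigma}$, where $e,f,g$ are the edges of a triangle. No four meet in codimension two.
\end{lemm}

\begin{proof}
Such triples do meet in codimension two. Conversely, suppose that
\[
a\,y_{e,\alpha}+b\,y_{f,\beta}+c\,y_{g,\gamma}=0,\qquad abc\neq 0,
\]
for three distinct hyperplanes, with $\alpha\subseteq S(e)$, $\beta\subseteq S(f)$ and $\gamma\subseteq S(g)$. Setting $t=0$ gives $ay_e+by_f+cy_g=0$. So either $e=f=g$, or $e,f,g$ form a triangle.

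In the first case $a+b+c=0$. Some cut $K$ lies in exactly one or exactly two of $\alpha,\beta,\gamma$. The coefficient of $t_K$ then shows that one of $a,b,c$ vanishes, a contradiction.

In the second case, let $K$ cross $e$ and $f$. Then $ay_e(\one_K)=-by_f(\one_K)\neq 0$, so the coefficient of $t_K$ shows that $K\in\alpha$ if and only if $K\in\beta$. The same holds for the other two pairs of edges, and we may take $\sigma=\alpha\cup\beta\cup\gamma$.

Since $S(g)\subseteq S(e)\cup S(f)$, two members of a triple determine the third. This gives the last assertion.
\end{proof}

We now substitute $t_K=\delta(z)u_K$. This gives $y_{e,\alpha}=y_e\cdot F_{e,\alpha}$, where
\[
F_{e,\alpha}(z,u)=1+\frac{\delta(z)}{y_e(z)}\sum_{K\in\alpha}y_e(\one_K)\,u_K
\]
is a polynomial.

\begin{defi}
Let $X_r\subset\CC^r\times\CC^{\Kk}$ be the set of points $(z,u)$ at which no $F_{e,\alpha}$ vanishes, and let $G_r=\pi_1(X_r)$.
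\end{defi}

By definition, $G_r$ is a hypersurface group. For instance, $X_2$ is the complement of nine cubics in $\CC^5$.

\begin{lemm}\label{quotient}
The group $G_r$ is the quotient of $\Pi$ by the normal closure of elements $\nu_e$, one for each edge $e$. The element $\nu_e$ is a product of meridians of the hyperplanes $H_{e,\alpha}$, with exactly one factor for each $\alpha\subseteq S(e)$.
\end{lemm}

\begin{proof}
Since $\delta(z)\neq0$ on $U$, the substitution identifies $U$ with $X_r\setminus\{\delta=0\}$. The components of $X_r\cap\{\delta=0\}$ are the divisors $X_r\cap\{y_e=0\}$, and we let $\nu_e$ be their meridians.

Choose $z^0$ at which $y_e$ is the only vanishing factor of $\delta$, and $v$ with $y_e(v)=1$. As $X_r$ contains $\{u=0\}$, we may represent $\nu_e$ by the loop $(z^0+sv,0)$, with $|s|=\varepsilon$ small. This loop has the same expression in the coordinates $(z,t)$. For $t^0$ small and general, it is freely homotopic in $U$ to the boundary of the disc $(z^0+sv,t^0)$, $|s|\leq\varepsilon$. This disc meets each $H_{e,\alpha}$ once and transversally, at distinct points, and meets no other hyperplane of the arrangement.
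\end{proof}

\section{Commutator structure}\label{seccomm}

The following lemma gives control over the discrete group $\Pi$.

\begin{lemm}\label{doubling}
Let $V$ be the complement of finitely many affine hyperplanes in a complex vector space $W$, and let $0\neq v\in W$. Set
\[
V'=\{(x,t)\in W\times\CC;\ x\in V,\ x+tv\in V\},
\]
and let $p(x,t)=x$ and $p'(x,t)=x+tv$. Then $(p_*,p'_*):\pi_1(V')\to\pi_1(V)\times\pi_1(V)$ is injective.
\end{lemm}

\begin{proof}
Write $W=W_0\times\CC$ with $v=(0,1)$. There are a hyperplane complement $B\subseteq W_0$ and distinct affine functions $a_1,\dots,a_k$ on $W_0$ such that
\[
V=\{(w,s);\ w\in B,\ s\neq a_i(w)\text{ for all }i\}.
\]
We identify $V'$ with the set of triples $(w,s,s')$ such that $(w,s)$ and $(w,s')$ lie in $V$. Then $p$ forgets $s'$ and $p'$ forgets $s$. Put $c(w)=1+\sum_i|a_i(w)|$. The continuous maps
\[
j(w,s)=(w,s,c(w))\quad\text{and}\quad j'(w,s)=(w,c(w),s)
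\]
are sections of $p$ and $p'$ respectively. Let $V^\circ\subseteq V$ be the dense Zariski open set on which the values $a_i(w)$ are distinct. Take base points $(w_0,c(w_0))\in V^\circ$ and $(w_0,c(w_0),c(w_0))\in V'$. Over $V^\circ$ the map $p$ is a fibre bundle, and its fibre $L$ through the base point is contained in $j'(V)$.

Let $g\in\ker p_*$, and represent it by a loop $\ell$ in $p^{-1}(V^\circ)$. The loop $\ell\cdot(jp\ell)^{-1}$ has trivial projection in $\pi_1(V^\circ)$, so it is homotopic to a loop in $L$. Moreover, $jp\ell$ is trivial in $\pi_1(V')$ because $p_*g=1$. Hence $g$ comes from $\pi_1(L)$, and so $g=j'_*h$ for some $h\in\pi_1(V)$. If also $p'_*g=1$, then $h=1$ and $g=1$.
\end{proof}

\begin{prop}\label{injective}
The map $(p_{\sigma*})_\sigma:\Pi\to\prod_{\sigma\subseteq\Kk}\pi_1(\Conf)$ is injective.
\end{prop}

\begin{proof}
List the cuts as $K_1,\dots,K_m$, and define $U_i\subset\CC^r\times\CC^i$ like $U$, using only the first $i$ cuts. Then $U_0=\Conf$ and $U_m=U$. In the notation of Lemma \ref{doubling} we have $U_{i+1}=U_i'$ for $v=(\one_{K_{i+1}},0)$. The $2^m$ composites of the maps $p$ and $p'$ are the maps $p_\sigma$, so it suffices to apply the lemma $m$ times.
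\end{proof}

For a hyperplane $H$ of the arrangement, denote by $N_H\subseteq\Pi$ the normal closure of a meridian of $H$, and by $\ov N_H$ its image in $G_r$.

\begin{lemm}\label{supports}\leavevmode
\begin{enumerate}
\item If $\Phi_{H_1}\cap\dots\cap\Phi_{H_k}=\emptyset$, then $N_{H_1}\cap\dots\cap N_{H_k}=1$.
\item Each $\ov N_H$ is abelian.
\end{enumerate}
\end{lemm}

\begin{proof}
If $\sigma\notin\Phi_H$, then $H$ is none of the hyperplanes $H_{e,\sigma}$. So $p_\sigma$ sends a general point of $H$ into $\Conf$, and $p_{\sigma*}(N_H)=1$. Now (1) follows from Proposition \ref{injective}.

Let $H=H_{e,\alpha}$, and let $M\subseteq G_r$ be the product of the normal subgroups $\ov N_{H_{e,\beta}}$ with $\beta\subseteq S(e)$ and $\beta\neq\alpha$. The corresponding faces are disjoint from $\Phi_H$. Normal subgroups with trivial intersection commute, so $M$ centralizes $\ov N_H$ by (1). On the other hand, the relation $\nu_e=1$ shows that a meridian of $H$ lies in $M$. Hence $\ov N_H\subseteq M$, which proves (2).
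\end{proof}

For a group $G$, write $\Gamma_1G=G$ and $\Gamma_{k+1}G=[G,\Gamma_kG]$, and let $\gr\,G=\bigoplus_k\Gamma_kG/\Gamma_{k+1}G$ be the associated Lie ring. The classes $x_H$ of the meridians form a basis of $\gr_1\Pi=H_1(U,\ZZ)$. We write $x_{e,\sigma}$ for $x_{H_{e,\sigma}}$.

Near a general point of an intersection $L$ of codimension two, the product of the local meridians is central in the local fundamental group. Hence $[x_H,\sum_{H'\supset L}x_{H'}]=0$ whenever $H\supset L$. By Lemma \ref{flats}, these relations read:
\begin{enumerate}
\item[(R1)] $[x_{e,\sigma},\,x_{f,\sigma}+x_{g,\sigma}]=0$ whenever $e,f,g$ are the edges of a triangle.
\item[(R2)] $[x_H,x_{H'}]=0$, unless $H=H_{e,\sigma}$ and $H'=H_{f,\sigma}$ for some $\sigma$ and some edges with $|e\cap f|=1$.
\end{enumerate}
In $\gr\,G_r$, Lemma \ref{quotient} gives in addition:
\begin{enumerate}
\item[(R3)] $\sum_{\alpha\subseteq S(e)}x_{e,\alpha}=0$ for every edge $e$.
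\end{enumerate}

\begin{theo}\label{nilpotent}
The group $G_r$ is nilpotent of class at most $r$. In $\gr\,G_r$, any iterated bracket of the generators $x_H$ with a repeated entry vanishes.
\end{theo}

\begin{proof}
The group $G_r$ is the product of the finitely many abelian normal subgroups $\ov N_H$. So it is nilpotent, by Fitting's theorem.

An iterated bracket of $x_{H_1},\dots,x_{H_k}$ is the class of the corresponding commutator of meridians. If $x_H$ occurs twice, then the smallest subcommutator containing both occurrences lies in $[\ov N_H,\ov N_H]=1$. This proves the second assertion.

In $\Pi$, the same commutator lies in $N_{H_1}\cap\dots\cap N_{H_k}$. By Lemma \ref{supports}, it is trivial unless the faces $\Phi_{H_i}$ have a common element $\sigma$. Therefore $\gr\,G_r$ is the sum of the Lie subrings $L^\sigma$, where $L^\sigma$ is generated by the elements $x_{e,\sigma}$.

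Fix $\sigma$ and write $x_{ij}=x_{\{i,j\},\sigma}$. Let $L_j$ be the Lie subring generated by $x_{0j},\dots,x_{j-1,j}$. For distinct $a,b<j$, relations (R1) and (R2) give
\[
[x_{ab},x_{aj}]=[x_{aj},x_{bj}]\quad\text{and}\quad[x_{ab},x_{ij}]=0\ \text{ for }i<j,\ i\neq a,b.
\]
Hence $L_i$ normalizes $L_j$ for $i<j$, and $L^\sigma=L_1+\dots+L_r$. Each $L_j$ has at most $r$ generators, so any bracket of $r+1$ of them has a repeated entry. Thus $\gr_{r+1}G_r=0$. Since $G_r$ is nilpotent, $\Gamma_{r+1}G_r=1$.
\end{proof}

\section{A 1-model and its weights}\label{secweights}

We now show that (R1)--(R3) present the Malcev Lie algebra. The \emph{holonomy Lie algebra} $\h(G)$ of a finitely generated group $G$ is the quotient of the free Lie algebra on $H_1(G,\QQ)$ by the ideal generated by
\[
\ker\big(\Lambda^2H_1(G,\QQ)\longrightarrow\gr_2G\otimes\QQ\big).
\]
For a central hyperplane arrangement, this kernel is spanned by the relations attached above to the intersections of codimension two \cite{Ko}. So $\h(\Pi)$ is presented by (R1) and (R2).

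The next result is due to Kohno \cite{Ko}, building on Morgan \cite{Mo}. We recall the argument in the form used in \cite[Section 5]{Ci}.

\begin{prop}\label{formal}
Let $G$ be a hypersurface group. Then the natural map $\h(G)\to\gr\,G\otimes\QQ$ is an isomorphism, and the rational Malcev Lie algebra of $G$ is isomorphic to the degree completion of $\h(G)$.
\end{prop}

\begin{proof}
Write $G=\pi_1(Y)$ with $Y=\CC^N\setminus\{f=0\}$. Let $\Mm$ be the algebra of forms generated by the $df_i/f_i$, where $f_i$ runs over the irreducible factors of $f$. Its differential is zero and $\Mm^1\cong H^1(Y,\CC)$. Its elements have logarithmic poles on a normal crossings compactification, so $\Mm$ injects into $H^*(Y,\CC)$ by \cite[Section 3.2]{De}. The inclusion of $\Mm$ in the complex de Rham algebra is thus bijective on $H^1$ and injective on $H^2$. In other words, $\Mm$ is a 1-model.

Give $\Mm^k$ the weight $2k$. The weights pass to the 1-minimal model, which is dual to the complex Malcev Lie algebra \cite{Su}. The latter is therefore the completion of a graded Lie algebra with generators of weight $-2$ and relations of weight $-4$. Such relations are quadratic, which proves both statements over $\CC$. They descend to $\QQ$ by \cite[Section 12]{Su}; see also \cite{SW}.
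\end{proof}

\begin{theo}\label{presentation}
The rational Malcev Lie algebra of $G_r$ is isomorphic to the Lie algebra $\g_r$ with generators $x_H$ and relations \textup{(R1)}, \textup{(R2)} and \textup{(R3)}. Moreover, the natural map $\g_r\to\gr\,G_r\otimes\QQ$ is an isomorphism.
\end{theo}

\begin{proof}
Let $N$ be the kernel of $\Pi\to G_r$. The abelian group $N/[N,\Pi]$ is generated by the $\nu_e$. Their classes $n_e=\sum_{\alpha\subseteq S(e)}x_{e,\alpha}$ are linearly independent in $H_1(U,\ZZ)$, so $N\cap\Gamma_2\Pi=[N,\Pi]$. It follows that
\[
\gr_1G_r=\gr_1\Pi\Big/\sum_e\ZZ\, n_e\quad\text{and}\quad\gr_2G_r=\gr_2\Pi\Big/\sum_e[n_e,\gr_1\Pi].
\]
Hence $\h(G_r)$ is the quotient of $\h(\Pi)$ by the ideal generated by the $n_e$, which is $\g_r$. Now apply Proposition \ref{formal}. No completion is needed, since $G_r$ is nilpotent.
\end{proof}

For $1\leq i\leq r$, let $e_i=\{i-1,i\}$ and $\xi_i=x_{e_i,S(e_i)}$.

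\begin{lemm}\label{nonzero}
The element $\zeta=[\xi_1,[\xi_2,\dots,[\xi_{r-1},\xi_r]\dots]]$ is non-zero in $\g_r$.
\end{lemm}

\begin{proof}
Let $A$ be the rational group algebra of the symmetric group on $\{0,\dots,r\}$, and let $s_e\in A$ be the transposition of the edge $e$. For $\sigma\subseteq\Kk$ and $H=H_{e,\alpha}$, set
\[
\rho_\sigma(x_H)=\begin{cases}s_e&\text{if }\sigma\in\Phi_H,\\0&\text{otherwise.}\end{cases}
\]
We check that this defines a Lie algebra map $\rho_\sigma:\h(\Pi)\to A$. If two of the three generators in a relation (R1) have non-zero image, then so does the third, because $S(g)\subseteq S(e)\cup S(f)$. In this case $[s_e,s_f+s_g]=0$, as conjugation by $s_e$ exchanges $s_f$ and $s_g$. If two distinct generators in a relation (R2) have non-zero image, then their edges are disjoint, and the transpositions commute.

On the degree $r$ part of $\h(\Pi)$, define the linear map
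\[
\Delta=\sum_{\sigma\subseteq\Kk}(-1)^{|\Kk\setminus\sigma|}\rho_\sigma .
\]
In degree $r$, the ideal generated by the $n_e$ is spanned by the brackets
\[
b=[x_{H_1},[x_{H_2},\dots,[x_{H_{r-1}},n_e]\dots]].
\]
The edges of $H_1,\dots,H_{r-1}$ are too few to connect the $r+1$ vertices. Let $K$ be a connected component of the resulting graph with $0\notin K$. Then $K$ is a cut which crosses none of these edges. Also, $\rho_\sigma(n_e)=s_e$ for every $\sigma$. Hence $\rho_\sigma(b)=\rho_{\sigma\cup\{K\}}(b)$ for all $\sigma$, and $\Delta(b)=0$. So $\Delta$ is defined on the degree $r$ part of $\g_r$.

Every cut crosses some $e_i$. Therefore $\rho_\sigma(\zeta)=0$ unless $\sigma=\Kk$, and
\[
\Delta(\zeta)=[s_{e_1},[s_{e_2},\dots,[s_{e_{r-1}},s_{e_r}]\dots]].
\]
This is a signed sum of $2^{r-1}$ words, each containing every simple transposition once. There is one word for each choice of the relative orders of $s_{e_i}$ and $s_{e_{i+1}}$, for $1\leq i<r$. These words are reduced and admit only commutation moves, which preserve the relative orders. So they represent distinct permutations, and $\Delta(\zeta)\neq0$.
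\end{proof}

\begin{prop}\label{triangular}
The Lie algebra $\n$ of strictly upper triangular rational matrices of size $r+1$ embeds in $\g_r$, by sending the matrix unit $E_{i-1,i}$ to $\xi_i$.
\end{prop}

\begin{proof}
By (R2) we have $[\xi_i,\xi_j]=0$ for $|i-j|\geq2$. By Theorems \ref{nilpotent} and \ref{presentation} we have $[\xi_i,[\xi_i,\xi_j]]=0$ for $|i-j|=1$. These are the Serre relations, which present $\n$ \cite[Theorem 9.11]{Ka}, so the map is well defined. A non-zero kernel would contain the centre $\QQ E_{0,r}$ of $\n$. But $E_{0,r}$ is sent to $\zeta\neq0$.
\end{proof}

\section{Finite subgroups}\label{secfinite}

To deal with torsion, we need two operations on hypersurface groups. The first is a variant of the substitution in Section \ref{seccubes}.

\begin{lemm}\label{central}
Let $G$ be a hypersurface group, $\mu\in G$ a meridian and $k\geq1$. The largest quotient of $G$ in which $\mu^k$ is central is a hypersurface group, and the quotient map sends meridians to meridians.
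\end{lemm}

\begin{proof}
Let $G=\pi_1(Y)$, where $Y=\CC^N\setminus\{f=0\}$ and $f$ is reduced. Let $\mu$ be a meridian at the smooth point $x_0$ of $\{f=0\}$, and choose $v$ with $df_{x_0}(v)\neq0$. Then
\[
f(x_0+y^kv+y^{k+1}u)=y^kF(y,u),
\]
where $F$ is a polynomial on $\CC\times\CC^N$ with $F(0,u)=df_{x_0}(v)$. Let $Y'=\{F\neq0\}$. The substitution identifies $Y'\setminus\{y=0\}$ with $\CC^*\times Y$. Taking $u=0$, we see that a meridian of $\{y=0\}$ is $(1,\mu^k)\in\ZZ\times G$. Killing this element identifies $\mu^{-k}$ with the central generator of $\ZZ$, so $\pi_1(Y')$ is the required quotient. The quotient map is induced by the inclusion of the slice $\{y=1\}\cong Y$, and so preserves meridians.
\end{proof}

\begin{lemm}\label{wreath}
Let $G$ be a hypersurface group and $n\geq2$. Then $G^n\rtimes B_n$ and $G^n\rtimes\ZZ$ are hypersurface groups, where the braid group $B_n$ permutes the factors and $\ZZ$ shifts them cyclically. The standard generators of $B_n$ and of $\ZZ$ are meridians, and so are the meridians of each factor $G$.
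\end{lemm}

\begin{proof}
Keep the notation $Y=\CC^N\setminus\{f=0\}$. Let $T$ be the affine space of all monic polynomials of degree $n$ in the first case, and the line $\{x^n-a\}$ in the second. Let $T^\circ\subset T$ consist of the polynomials with simple roots, so that $\pi_1(T^\circ)$ is $B_n$ or $\ZZ$. Consider the pairs $(P,Q)$, with $P\in T^\circ$ and $Q:\CC\to\CC^N$ a polynomial map of degree less than $n$, such that
\[
\prod_{P(x)=0}f(Q(x))\neq0.
\]
This product is a polynomial in the coefficients of $P$ and $Q$, so these pairs form a hypersurface complement. By Lagrange interpolation, it is a bundle over $T^\circ$ with fibre $Y^n$, whose monodromy permutes the factors as it permutes the roots. A constant map $Q$ with value in $Y$ gives a section. This yields the semidirect products. The meridians in the statement are seen in this section and in a fibre.
\end{proof}

\begin{prop}\label{pgroups}
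Every finite $p$-group embeds in a nilpotent hypersurface group.
\end{prop}

\begin{proof}
Let $W_0=1$ and $W_{k+1}=(W_k)^p\rtimes\ZZ/p$, the iterated wreath products. We construct hypersurface groups $E_k$, with meridians $\mu_1,\dots,\mu_k$, together with:
\begin{itemize}
\item a surjection $E_k\to W_k$ whose kernel $Z_k$ is central and generated by the $\mu_i^p$;
\item a homomorphism $\lambda_k:E_k\to\ZZ^k$ sending the $\mu_i$ to the standard basis.
\end{itemize}
Start with $E_0=1$. Given $E_k$, form $(E_k)^p\rtimes\ZZ$ as in Lemma \ref{wreath}. Place $\mu_1,\dots,\mu_k$ in the first factor and let $\mu_{k+1}$ be the generator of $\ZZ$. This group surjects onto $W_{k+1}$, with kernel normally generated by $\mu_1^p,\dots,\mu_{k+1}^p$. Define $E_{k+1}$ by making these elements central, using Lemma \ref{central} repeatedly. Define $\lambda_{k+1}$ by summing $\lambda_k$ over the $p$ factors and recording the coordinate in $\ZZ$.

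As a central extension of a finite $p$-group, $E_k$ is nilpotent. Since $\lambda_k$ is injective on $Z_k$, we have $Z_k\cap[E_k,E_k]=1$, and so $[E_k,E_k]\cong[W_k,W_k]$. The abelianization of $W_k$ is killed by $p$, so the diagonal copy of $W_k$ lies in $[W_{k+1},W_{k+1}]$. Hence $W_k$ embeds in $E_{k+1}$. Finally, $W_k$ is a Sylow $p$-subgroup of the symmetric group of degree $p^k$, so it contains every group of order $p^k$.
\end{proof}

For $n\geq3$, let $\ov B_n$ be the largest quotient of $B_n$ in which the square $c$ of a standard generator is central. Pure braids are products of conjugates of $c^{\pm1}$, so the kernel of $\ov B_n\to S_n$ is generated by $c$. As $c$ has exponent sum $2$, we get
\[
\ov B_n\cong\{(s,m)\in S_n\times\ZZ;\ \mathrm{sign}(s)=(-1)^m\}.
\]
In particular, $\ov B_n$ contains the alternating group $A_n=A_n\times\{0\}$.

\begin{prop}\label{finite}
For every $n\geq3$ there is a finite plane curve group containing $A_n$.
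\end{prop}

\begin{proof}
Apply the construction of Lemma \ref{central}, with $k=2$, to the discriminant of monic polynomials of degree $n$. We obtain $Y'=\{F\neq0\}\subset\CC^{n+1}$ with $\pi_1(Y')=\ov B_n$. The point $(y,u)$ corresponds to the polynomial $P_0+y^2v+y^3u$, where $P_0$ is monic of degree $n$ and $v,u$ have smaller degree.

Consider the complement in $\PP^{n+1}$ of the closure of $\{F=0\}$. Its fundamental group is the quotient of $\ov B_n$ by the normal closure of the loop $\ell$ given by $(sy_0,su_0)$, where $(y_0,u_0)$ is general and $s$ runs along a large circle. As $s\to\infty$, one root of $P_0+s^2y_0^2v+s^4y_0^3u_0$ tends to infinity, and the others tend to the $n-1$ distinct roots of $u_0$. So the roots trace a pure braid. The generator of $\pi_1(\CC^*)$ maps to $c^{-1}$, and hence $\ell=c^m$ for some $m$. The winding number of $F$ along $\ell$ is $\deg F>0$, so $m\neq0$. The group $\ov B_n/\langle c^m\rangle$ is finite and contains $A_n$. It remains to take a general plane section.
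\end{proof}

\section{Main Theorem}

We use the following classical facts on a finitely generated nilpotent group $H$ (see \cite{Se}). It is residually finite and virtually torsion-free, and its torsion elements form a finite normal subgroup. If $H$ is torsion-free, then it embeds in some $\UT_n(\ZZ)$. In this case it also embeds in its rational Malcev completion, and every element of the completion has a positive power in $H$.

\begin{theo}\leavevmode
\begin{enumerate}
\item For every $r\geq1$, the plane curve group $G_r$ is nilpotent of class exactly $r$, and all of its finite index subgroups contain a copy of $\UT_{r+1}(\ZZ)$.
\item Every finitely generated nilpotent group embeds in a nilpotent plane curve group.
\item Every finitely generated virtually nilpotent group embeds in a virtually nilpotent plane curve group, and every finite group embeds in a finite one.
\end{enumerate}
\end{theo}

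\begin{proof}
Let $G\subseteq G_r$ have finite index. Shrinking it, we may assume that $G$ is torsion-free. Its rational Malcev completion is $\exp\g_r$, by Theorem \ref{presentation}. Choose $d\geq1$ such that $\exp(d\xi_i)\in G$ for all $i$. By Proposition \ref{triangular}, these elements generate a group isomorphic to the one generated by the matrices $I+dE_{i-1,i}$. The latter is conjugate to $\UT_{r+1}(\ZZ)$ by a rational diagonal matrix. In particular $G_r$ has class at least $r$, and Theorem \ref{nilpotent} gives the opposite inequality. This proves (1).

Let $H$ be finitely generated and nilpotent, with torsion subgroup $T$. Choose a finite quotient $Q$ of $H$ into which $T$ injects. Then $H$ embeds in $H/T\times Q$. By (1), the group $H/T$ embeds in some $G_r$. The group $Q$ is the product of its Sylow subgroups, and Proposition \ref{pgroups} applies to each of them. A finite product of nilpotent hypersurface groups is a nilpotent hypersurface group, so (2) follows.

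Now let $H$ be finitely generated and virtually nilpotent. Choose a torsion-free nilpotent normal subgroup $H_0$ of finite index $m$, and an embedding of $H_0$ in some $G_r$. By the Kaloujnine--Krasner theorem, $H$ embeds in $(H_0)^m\rtimes S_m$. Set $n=m+2$, and embed $S_m$ in $A_n$ by letting odd permutations exchange the last two points. Then $H$ embeds in
\[
(G_r)^n\rtimes A_n\subseteq(G_r)^n\rtimes\ov B_n .
\]
The group on the right is obtained from $(G_r)^n\rtimes B_n$ by making $c$ central, since pure braids act trivially on $(G_r)^n$. So it is a hypersurface group, by Lemmas \ref{central} and \ref{wreath}. It contains the nilpotent group $(G_r)^n\times\langle c\rangle$ with finite index. Finally, a finite group embeds in some $A_n$, and Proposition \ref{finite} completes the proof of (3).
\end{proof}

\end{document}
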